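\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\usepackage{hyperref}

\begin{document}
\title[Positive duality structures and orthoscheme triangulations]
{Positive duality structures and orthoscheme triangulations of piecewise constant curvature manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A duality structure on a triangulated manifold assigns a center to each simplex so that primal and dual cells meet orthogonally. It is positive if every center lies in the interior of its simplex. We prove that every compact piecewise Euclidean, hyperbolic, or spherical manifold, of any dimension, has a subdivision that carries a positive duality structure. The same holds for every finite simplicial complex with such a geometry. It follows that all of these spaces have face-to-face triangulations by orthoschemes. In particular, we prove Hadwiger's 1956 conjecture that every simplex can be dissected into finitely many orthoschemes, in all dimensions and all three geometries, and we show that every compact Euclidean polyhedron has a nonobtuse triangulation. The Euclidean result is uniform in the shapes of the simplices, and this gives arbitrarily fine triangulations with positive duality structures on every compact Riemannian manifold.
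\end{abstract}
\maketitle

\section{Introduction}

To give a geometry to the Poincar\'e dual of a triangulation, one chooses a center for each simplex in such a way that dual cells are orthogonal to primal ones. Glickenstein and Thomas \cite{GT}, extending \cite{G3} and \cite{G5}, define these duality structures in Euclidean, hyperbolic, and spherical backgrounds and use them to classify discrete conformal structures on surfaces. Their centers may lie outside the simplices, so partial edge lengths, heights, and dual volumes are signed quantities.

The signs matter. The convexity theorem for the curvature functional in \cite{GT} assumes that all partial edge lengths and heights are positive. The discrete Laplacian needs positive dual volumes for its maximum principle, and the Hodge stars of discrete exterior calculus \cite{DHLM} need them to be positive definite. All of these quantities are positive if every center is interior to its simplex. One would therefore like to know whether this can always be arranged, without changing the metric, by subdividing. For piecewise flat surfaces it can, since they have acute triangulations. In higher dimensions the question contains two old problems: Hadwiger's conjecture on dissections into orthoschemes, and the existence of nonobtuse triangulations of polyhedra.

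In this paper we answer the question affirmatively in every dimension and in each background geometry. We first fix the definitions and then state the results.

\subsection{Geometric structures on triangulations}

\begin{definition}
Let $\G$ be $\E$, $\H$, or $\S$. A \emph{piecewise constant curvature complex} with background $\G$ is a finite dimensional simplicial complex $K$ with edge lengths for which each simplex is realized as a nondegenerate geodesic simplex in $\G$. If $\G=\E$ we call $K$ \emph{piecewise flat}.
\end{definition}

We do not require $K$ to be a manifold. Subdivisions are always face to face, consist of geodesic simplices, and keep the metric of $K$. We write $\tau<\sigma$ when $\tau$ is a proper face of $\sigma$. The \emph{carrier} of a point is the smallest cell containing it.

\subsubsection{Positive duality structures}

\begin{definition}
A \emph{positive duality structure} on $K$ is a choice of a point $c_\sigma$ in the relative interior of each simplex $\sigma$ such that, whenever $\tau<\sigma$, the segment from $c_\tau$ to $c_\sigma$ is orthogonal to $\tau$.
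\end{definition}

These are the duality structures of \cite{GT} whose centers are all interior. The simplices spanned by the centers of chains $\sigma_1<\dots<\sigma_m$ form a subdivision $K^\sharp$ of $K$. The dual cell of $\sigma$ is the union of those whose chain begins with $\sigma$.

\begin{definition}
An \emph{orthoscheme} is a simplex whose vertices can be ordered $p_0,\dots,p_n$ so that the faces $p_0\cdots p_i$ and $p_i\cdots p_n$ are orthogonal at $p_i$ for every $i$.
\end{definition}

In Euclidean space this says that the edges $p_ip_{i+1}$ are mutually orthogonal. Note that every simplex of $K^\sharp$ is an orthoscheme.

\subsubsection{Weights}

Suppose the vertices $v$ of a Euclidean simplex $\sigma$ carry real weights $w_v$. There are a unique point $c_\sigma$ of the affine span $\aff\sigma$ and a unique number $P_\sigma$ such that
\begin{equation}\label{eqn:center}
|c_\sigma-v|^2-w_v=P_\sigma\quad\text{for every vertex $v$ of $\sigma$.}
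\end{equation}
We call $c_\sigma$ the \emph{center} of the weighted simplex. If $\tau<\sigma$, the Pythagorean theorem gives
\begin{equation}\label{eqn:pythagoras}
c_\sigma-c_\tau\perp\tau,\qquad |c_\sigma-c_\tau|^2=P_\sigma-P_\tau.
\end{equation}
Thus weights on a piecewise flat complex determine a duality structure.

\begin{definition}
A family of Euclidean simplices of bounded dimension has \emph{bounded shape} if their Gram matrices lie in a compact set of positive definite matrices. A family of weighted simplices, closed under taking faces, is \emph{uniformly positive} if it has bounded shape, the weights are bounded, and the barycentric coordinates of all centers have a common positive lower bound.
\end{definition}

Bounded shape includes upper and lower bounds on size. The center depends continuously on the Gram matrix and the weights, so uniform positivity survives uniformly small changes of both.

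\subsection{Main theorems}

\subsubsection{Existence of positive duality structures}

\begin{theorem}\label{thm:main}
Every finite piecewise constant curvature complex, of any dimension and with any background geometry, has a subdivision that carries a positive duality structure.
\end{theorem}

This theorem is deduced from Theorem \ref{thm:uniform} in Section \ref{sec:curved}.

\subsubsection{Triangulation by orthoschemes}

Passing from the subdivision $T$ of Theorem \ref{thm:main} to $T^\sharp$ gives the following.

\begin{theorem}\label{thm:orthoschemes}
Every finite piecewise constant curvature complex has a subdivision all of whose simplices are orthoschemes.
\end{theorem}

A finite union of compact convex polytopes in $\G$ can be triangulated so that each polytope is a subcomplex, and a Euclidean orthoscheme has no obtuse dihedral angle. We obtain two corollaries.

\begin{corollary}[Hadwiger's conjecture]
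For every $n$, each simplex in $\E^n$, $\H^n$, or $\S^n$ can be dissected into finitely many orthoschemes. The dissection can be taken face to face.
\end{corollary}

\begin{corollary}
Every compact polyhedron in $\E^n$, convex or not, has a face-to-face triangulation in which all dihedral angles are at most $\pi/2$.
\end{corollary}

\subsubsection{Uniformity and Riemannian manifolds}

The statement that we prove by induction on dimension is the following.

\begin{theorem}\label{thm:uniform}
Let $K$ be a piecewise flat complex of dimension at most $n$, finite or infinite, whose simplices have bounded shape. Then $K$ has a subdivision with weights that is uniformly positive.
\end{theorem}

The proof is completed in Section \ref{sec:euclidean}. Since the theorem applies to disjoint unions, its constants, and the number of pieces into which a simplex is cut, depend only on $n$ and the bounds on shape. This uniformity has a consequence for smooth metrics, proven in Section \ref{sec:curved}.

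\begin{theorem}\label{thm:riemannian}
Let $M$ be a compact Riemannian manifold with a smooth triangulation. For all large $N$ there is a weighted subdivision $T_N$ such that, when each edge of $T_N$ is assigned $N$ times its Riemannian length, the resulting Euclidean simplices form a uniformly positive family, with constants independent of $N$.
\end{theorem}

\subsection{Comparison with previous work}

In dimension two, an acute triangulation is a positive duality structure with zero weights. Burago and Zalgaller \cite{BZ} constructed acute triangulations of polyhedral surfaces, and Colin de Verdi\`ere and Marin \cite{CM} treated Riemannian surfaces. For nonobtuse and acute triangulations of polygons see \cite{BGR}, \cite{BMR}, and \cite{Bis}. Acute triangulations cannot serve in high dimensions, since there are none of $\R^n$ for $n\geq5$; see \cite{KPP}.

Hadwiger posed his conjecture in \cite{Had}. The Euclidean case was known for $n\leq5$, by work of Lenhard \cite{Len}, Kharazishvili, and Tschirpke \cite{Tsc}. The survey \cite{BKKS} describes these results and the role of nonobtuse triangulations in discrete maximum principles. As far as we know, the conjecture was open for $n\geq6$, and the existence of face-to-face nonobtuse triangulations of general polyhedra was open even for $n=3$. Triangulations with interior centers have been sought by numerical optimization, without weights in \cite{VHGR} and with weights in \cite{MMGD}. For the weaker Delaunay condition on manifolds, see \cite{BDG}.

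The main step of our proof is Proposition \ref{prop:cylinder}, which joins a positive complex to any positive subdivision of it across a cylinder. With Theorem \ref{thm:uniform} in dimension $n-1$, it allows us to glue unrelated fine triangulations of $n$-dimensional pieces along any wall that meets the other faces at right angles. We then cut $K$ along such walls until only products, slabs, and round cones remain.

Several ingredients are borrowed. The horizontal slices of the cylinder are a variant of Edelsbrunner's mixed complex \cite{Ed}. The functions defining the walls are an explicit form of Thom--Mather control data \cite{Mat}. Changes of coordinates use Whitehead's secant approximation \cite{Mun}. We quote the edgewise subdivision \cite{EG} and, for one planar region, a theorem of Bishop \cite{Bis}.

Two questions are not settled here. We use weights in an essential way, so we do not obtain triangulations whose simplices contain their circumcenters. Also, our bound on the number of orthoschemes in a simplex depends on its shape as well as its dimension.

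\section{Basic calculations with weighted simplices}

In this section, implied constants depend only on the dimension and the constants in the hypotheses. If $T_1$ and $T_2$ are weighted piecewise flat complexes, we give the cell $\sigma_1\times\sigma_2$ of their orthogonal product the center $(c_{\sigma_1},c_{\sigma_2})$ and the number $P_{\sigma_1}+P_{\sigma_2}$. Equation \ref{eqn:pythagoras} then remains true, and $(T_1\times T_2)^\sharp$ is defined as before.

\begin{proposition}\label{prop:derived}
Let $T$ be a uniformly positive complex, or the product of two such complexes. For every sufficiently small $\beta>0$, the complex $T^\sharp$ is uniformly positive with the weights
\begin{equation}\label{eqn:derived weights}
w(c_\sigma)=P_\sigma+\beta^{1+\dim\sigma}.
\end{equation}
For $\tau<\sigma$, the center of the edge $c_\tau c_\sigma$ is $c_\tau+s(c_\sigma-c_\tau)$ with $0<s=O(\beta)$.
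\end{proposition}

\begin{proof}
The length $a=|c_\sigma-c_\tau|$ is bounded above and below. Equation \ref{eqn:center} for the edge reads $(2s-1)a^2=w(c_\tau)-w(c_\sigma)$, so Equation \ref{eqn:pythagoras} gives
\[
s=\frac{\beta^{1+\dim\tau}-\beta^{1+\dim\sigma}}{2a^2}.
\]
Consider a chain $\sigma_1<\dots<\sigma_m$, and let $s_j$ be this number for the edge $c_{\sigma_j}c_{\sigma_{j+1}}$. These edges are mutually orthogonal. Hence the center of the simplex they span is $c_{\sigma_1}+\sum_j s_j(c_{\sigma_{j+1}}-c_{\sigma_j})$, with barycentric coordinates
\[
1-s_1,\quad s_1-s_2,\quad\dots,\quad s_{m-2}-s_{m-1},\quad s_{m-1}.
\]
Since $s_j$ is comparable to $\beta^{1+\dim\sigma_j}$, these have a positive lower bound once $\beta$ is small and fixed.
\end{proof}

Next we locate the center of a tall simplex.

\begin{proposition}\label{prop:tall}
Let $\tau$ belong to a uniformly positive family, and let $a$ be a point at bounded distance from $\tau$. Suppose the vectors $b_1-a,\ b_2-b_1,\dots,b_m-b_{m-1}$ are nonzero, mutually orthogonal, and orthogonal to $\aff(\tau\cup\{a\})$. Put $L=|b_1-a|$. Give the points $b_j$ weights with
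\[
w(b_1)=(1-2t_0)L^2+O(1),\qquad 0<t_0\leq\tfrac14,
\]
and let $b_j+s_j(b_{j+1}-b_j)$ be the center of the edge $b_jb_{j+1}$. Then for large $L$ the center of the simplex spanned by $\tau,b_1,\dots,b_m$ is
\[
(1-t)p+\sum_{j=1}^m(s_{j-1}-s_j)b_j,\qquad s_0=t,\quad s_m=0,
\]
where $t=t_0+O(L^{-2})$, $p\in\aff\tau$, and $p=c_\tau+O(|t|)$.
\end{proposition}

\begin{proof}
Put the origin at $a$. The center $c$ projects to the center of each edge $b_jb_{j+1}$, so it has the stated form for some $t$. That is, $c=y+tb_1+z$, where $z=\sum_{j=1}^{m-1}s_j(b_{j+1}-b_j)$. If $e$ is the projection of the origin to $\aff\tau$, then $y$ lies in the translate $\aff\tau-te$. Since $c$ projects to $c_\tau$, we have $y=c_\tau-te$.

Equating the left sides of Equation \ref{eqn:center} for a vertex of $\tau$ and for $b_1$, and canceling $|z|^2$, we get
\[
t^2(|e|^2+L^2)+P_\tau=(1-t)^2(|e|^2+L^2)+|c_\tau-e|^2-w(b_1).
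\]
Thus $(1-2t)(L^2+|e|^2)=(1-2t_0)L^2+O(1)$, which gives the estimate for $t$. Finally, $p=y/(1-t)=c_\tau+t(c_\tau-e)/(1-t)$.
\end{proof}

\begin{proposition}\label{prop:cylinder}
Let $T$ be a uniformly positive complex. Let $T'$ be a subdivision of $T$ that is uniformly positive with weights of its own. There are $t_0,\beta,L_0>0$, depending only on the constants of $T$ and $T'$, with the following property. For $L_0\leq L\leq2L_0$, the product $T\times[0,L]$ has a uniformly positive triangulation whose bottom is $T'$, with its weights, and whose top is $T^\sharp$, with the weights of Equation \ref{eqn:derived weights} increased by $(1-2t_0)L^2$.
\end{proposition}

\begin{proof}
Start with $T'$ on the bottom. In order of increasing dimension, triangulate each prism $\sigma\times[0,L]$, $\sigma\in T$, as the cone from $(c_\sigma,L)$ over its bottom and sides. This gives $T^\sharp$ on the top.

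A simplex contained in neither end is spanned by some $\tau\in T'$ and points $b_j=(c_{\sigma_j},L)$, where $\tau\subset\sigma_1<\dots<\sigma_m$. By Equation \ref{eqn:pythagoras}, Proposition \ref{prop:tall} applies with $a=(c_{\sigma_1},0)$. Choose $t_0$ so small that $p$ is uniformly interior to $\tau$ whenever $0<t<2t_0$. Then choose $\beta$ so small that Proposition \ref{prop:derived} applies and gives $s_1<t_0/4$. Finally, choose $L_0$ so large that $|t-t_0|<t_0/2$. All the barycentric coordinates now have a positive lower bound.
\end{proof}

Note that no relation between the weights of $T$ and those of $T'$ is needed.

\section{Positive meshes on Riemannian polyhedra}\label{sec:meshes}

\subsection{Definitions}

From now on, a \emph{polyhedron} is a complex whose cells are copies of finitely many rational convex polytopes, glued by affine isomorphisms of faces. It may have infinitely many cells. A \emph{Riemannian metric} on it is a continuous metric on each cell, compatible with restriction to faces.

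We make a standing convention about uniformity. The restrictions to cells of any metric or conformal factor lie in a compact set of positive ones in the $C^0$ topology. The restrictions of any embedding or vector field lie in a compact set of embeddings or vector fields in the $C^1$ topology. Estimates written $o(1)$ are as $N\to\infty$ and are uniform over all cells.

We allow a Riemannian polyhedron $(Y,g)$ to have marked points, called \emph{poles}. Each pole $o$ comes with a closed round ball $B_o$ of a fixed radius. The balls are disjoint, $B_o$ meets only cells containing $o$, and $g$ is constant on each cell near $B_o$. There are no poles unless we specify them.

\begin{definition}
A Riemannian polyhedron $(Y,g)$ is \emph{meshable} if for every large real number $N$ it has a linear simplicial subdivision $T_N$, with weights at the vertices other than poles, such that:
\begin{enumerate}
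\item each pole $o$ is a vertex whose neighbors all lie on $\partial B_o$;
\item the weighted Euclidean simplices $(\tau,N^2g_x)$ form a uniformly positive family, where $N$ varies, $\tau\in T_N$ contains no pole, and $x\in\tau$.
\end{enumerate}
We call the $T_N$ \emph{meshes}.
\end{definition}

The same meshes work for every metric $g'$ with $(1-\mu)g\leq g'\leq(1+\mu)g$ that agrees with $g$ near the balls, where $\mu>0$ depends only on the constants of uniform positivity. We call $\mu$ a \emph{tolerance}. When we treat $T_N$ as a piecewise flat complex, we measure each edge using $N^2g$ at its midpoint. On each simplex $\tau$ as in (2), this metric differs from $N^2g_x$ by $o(1)$.

\begin{proposition}\label{prop:low}
If Theorem \ref{thm:uniform} holds in dimension $m$, then every Riemannian polyhedron of dimension at most $m$ is meshable.
\end{proposition}

\begin{proof}
Triangulate barycentrically and take the $\lceil N\rceil$-fold edgewise subdivision \cite{EG}. After dilation by $\lceil N\rceil$, the simplices in each cell are translates of finitely many simplices that do not depend on $N$. So for large $N$ these subdivisions are piecewise flat complexes of bounded shape. Apply Theorem \ref{thm:uniform} to their disjoint union. On the resulting simplices, the piecewise flat metric differs from $N^2g_x$ by $o(1)$.
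\end{proof}

\subsection{Changes of coordinates and products}

We will use the following fact.
\begin{itemize}
\item[($*$)] If a map $h$ of a convex polytope takes every face into itself, and $h-\id$ has Lipschitz constant less than $1$, then $h$ is a homeomorphism.
\end{itemize}
Indeed, $h$ is injective, and it is onto because it has degree one relative to the boundary. By convexity, it is enough to check the Lipschitz bound on each set of a finite closed cover.

Let $Y^\circ$ be obtained from $Y$ by deleting the interiors of some of the balls, possibly none. A \emph{smooth subdivision} of $Y^\circ$ is a homeomorphism $\phi:Y'\to Y^\circ$ from a polyhedron that maps each cell into a cell of $Y$ by a $C^1$ embedding. We require the preimages of the cells of $Y$, and of the boundaries of deleted balls, to be subcomplexes. Near each remaining ball, $\phi$ must be an affine isomorphism of cells, and the preimage of its center is a pole of $Y'$.

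\begin{proposition}\label{prop:transfer}
If $\phi:Y'\to Y^\circ$ is a smooth subdivision and $(Y',\phi^*g)$ is meshable, then $(Y,g)$ is meshable.
\end{proposition}

\begin{proof}
Let $\psi$ agree with $\phi$ at the vertices of the mesh $T_N$ of $Y'$ and be affine on its simplices. On the star of a pole, $\psi=\phi$. On every other simplex, bounded shape and the uniform continuity of $D\phi$ give $D\psi-D\phi=o(1)$. Hence $h=\psi\circ\phi^{-1}$ differs from the identity by $o(1)$, in both supremum and Lipschitz norms, on the image of each simplex.

Extend $h$ over each deleted ball by $h(o+s(x-o))=o+s(h(x)-o)$ for $x\in\partial B_o$ and $0\leq s\leq1$. The same estimates hold there. By ($*$), $h$ is a homeomorphism of every cell of $Y$. So the simplices $\psi(\tau)$, together with the cones from the centers of deleted balls, triangulate $Y$. Keep the weights. The metrics on the simplices $\psi(\tau)$ without poles have changed by $o(1)$.
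\end{proof}

In particular, meshability is invariant under maps that are diffeomorphisms on cells. We may therefore speak of it for a complex of curved cells, once that complex is known to be diffeomorphic to a polyhedron cell by cell.

\begin{proposition}\label{prop:product}
Let $(Y_1,g_1)$ and $(Y_2,g_2)$ be meshable, and let $f$ be a positive continuous function on $Y_1$. Then $(Y_1,f^2g_1)$ and $(Y_1\times Y_2,g_1+f^2g_2)$ are meshable. For constants $\eta>0$, the metrics $g_1+\eta^2g_2$ have a tolerance independent of $\eta$.
\end{proposition}

\begin{proof}
For the first claim, multiply the weight at each vertex $v$ by $f(v)^2$. On each simplex this is a common rescaling of metric and weights, up to $o(1)$.

For the second, regard the two meshes as piecewise flat complexes $T_1$ and $T_2$. Take $(T_1\times T_2)^\sharp$, and give the center of $\sigma_1\times\sigma_2$ the weight
\[
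P_{\sigma_1}+f(c_{\sigma_1})^2P_{\sigma_2}+\beta^{1+\dim\sigma_1+\dim\sigma_2}.
\]
On any one cell, $f$ is constant up to $o(1)$. Replacing it by a constant gives the situation of Proposition \ref{prop:derived}, with $T_2$ rescaled.

For the last claim, use the mesh of $Y_1$ with parameter $N$ and the mesh of $Y_2$ with parameter $\eta N$. The constants in Proposition \ref{prop:derived} then do not involve $\eta$.
\end{proof}

\subsection{Slabs and gluing}

\emph{From here to the end of Section \ref{sec:euclidean}, we fix $n\geq2$ and assume Theorem \ref{thm:uniform} in dimension $n-1$.} By Proposition \ref{prop:low}, every Riemannian polyhedron of dimension less than $n$ is then meshable.

To compare two meshes we first round their vertices. Let $W$ be a subcomplex disjoint from the balls, and let $M=m_0\lceil N\rceil$ for an integer $m_0$. Move each vertex in $W$ to a nearest point of its carrier whose coordinates, in the model polytope of the carrier, are multiples of $1/M$. By bounded shape, the vertex is at distance at least a constant times $1/N$ from the boundary of its carrier, and it moves by $O(1/(m_0N))$. For a large fixed $m_0$, fact ($*$) and the tolerance show that we still have meshes. We call them \emph{rounded} on $W$.

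Two rounded meshes of $W$, with the same $M$, have a common subdivision of bounded shape in the metric $N^2g$. To see this, dilate by $M$. Two simplices that lie in one cell and meet then have bounded diameters and vertices with bounded denominators. There are finitely many such pairs up to translation, so the barycentric subdivision of the complex of intersections has finitely many shapes.

\begin{proposition}\label{prop:slab}
Let $W$ be a polyhedron of dimension less than $n$.
\begin{enumerate}
\item $W\times[0,1]$ is meshable for every metric in which the two factors are orthogonal.
\item Any two families of rounded meshes of $(W,g)$ occur, with their weights, as the ends of meshes of $(W\times[0,\eta],g+ds^2)$. The constants of uniform positivity do not depend on $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the first claim of Proposition \ref{prop:product}, we may assume in both cases that the metric is $g_s+ds^2$ on $W\times[0,\eta]$. Apply Proposition \ref{prop:low} to the disjoint union of all the $(W,g_s)$. This gives rounded meshes $T^s$ of $(W,g_s)$, with constants independent of $s$; we suppress $N$ from the notation. In case (2), use the given meshes for $s=0$ and $s=\eta$.

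For any $s$ and $s'$, take a common subdivision of $T^s$ and $T^{s'}$ of bounded shape, with the piecewise flat metric given by $N^2g_s$. Apply Theorem \ref{thm:uniform} to the disjoint union of these complexes over all $s$, $s'$, and large $N$. We obtain uniformly positive common subdivisions $T^{s,s'}$. If $|s-s'|=O(1/N)$, then $T^{s,s'}$ is also uniformly positive in the piecewise flat metrics of $T^s$ and of $T^{s'}$ for large $N$, since all these metrics differ by $o(1)$. Choose $t_0,\beta,L_0$ in Proposition \ref{prop:cylinder} for the constants obtained so far.

For large $N$, divide $[0,\eta]$ into equal intervals of length $4L/N$, with $L_0\leq L\leq2L_0$. Over one such interval $[s,s']$, place
\[
T^s,\quad (T^s)^\sharp,\quad T^{s,s'},\quad (T^{s'})^\sharp,\quad T^{s'}
\]
at equally spaced levels. Both neighbors of $(T^s)^\sharp$ in this list are uniformly positive subdivisions of $T^s$. Proposition \ref{prop:cylinder} fills the two adjacent layers, and it assigns the same weights to $(T^s)^\sharp$ in both. The same holds for $(T^{s'})^\sharp$. On every simplex, the product metric used in that proposition differs from $N^2(g_s+ds^2)$ by $o(1)$. In case (2), only the lower bound on $N$ depends on $\eta$.
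\end{proof}

Let $Y=Y_1\cup Y_2$ be a union of subcomplexes, and suppose $W=Y_1\cap Y_2$ has dimension less than $n$ and misses the balls. We call $W$ an \emph{orthogonal wall} if there is a vector field $\nu$ on $Y_2$ with these properties: it vanishes near the balls; it is tangent to each cell not contained in $W$; along $W$ it is a unit vector orthogonal to $W$; and its flow pushes $W$ into $Y_2$ through a collar of $W$.

\begin{proposition}\label{prop:gluing}
If $Y_1$ and $Y_2$ are meshable and $W$ is an orthogonal wall, then $Y$ is meshable.
\end{proposition}

\begin{proof}
Insert a collar to form $Y'=Y_1\cup(W\times[0,\eta])\cup Y_2$. Let $g'$ equal $g$ on $Y_1$ and $Y_2$, and $g|_W+ds^2$ on the collar. Round the meshes of $Y_1$ and $Y_2$ on $W$, and join them by Proposition \ref{prop:slab}(2). This shows that $(Y',g')$ is meshable, with a tolerance independent of $\eta$.

Define $\phi:Y'\to Y$ to be the identity on $Y_1$, the flow of $\nu$ for time $s$ on $W\times\{s\}$, and the flow for time $\eta$ on $Y_2$. This is a smooth subdivision. Since $\nu$ is a unit normal along $W$, the ratio of $\phi^*g$ to $g'$ tends uniformly to $1$ as $\eta\to0$. Fix $\eta$ so that it is within the tolerance, and apply Proposition \ref{prop:transfer}.
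\end{proof}

\section{Orthogonal walls in a piecewise flat complex}\label{sec:walls}

Let $K$ be as in Theorem \ref{thm:uniform}. We will remove neighborhoods of the vertices, then of the edges, and so on, so that each neighborhood is an orthogonal product bounded by an orthogonal wall. The constructions in a simplex depend continuously on its Gram matrix, and their parameters are chosen once for the compact set of Gram matrices. They therefore obey the standing convention of Section \ref{sec:meshes}.

\subsection{Modified distance functions}

For a simplex $G$, let $\lambda_G(x)$ be the sum of the barycentric coordinates of $x$ at the vertices not in $G$. Let $\lambda_j(x)$ be $1$ minus the sum of the $j+1$ largest barycentric coordinates of $x$, so that $\lambda_{-1}=1$. By bounded shape, there is an integer $C\geq1$ such that
\[
\lambda_G(x)/C\leq\dist(x,G)\leq C\lambda_G(x)
\]
whenever $x$ lies in a simplex containing $G$. Put $\eps_j=\eps^{j+1}$, where $\eps>0$ is rational and sufficiently small. Implied constants in this section do not depend on $\eps$. Define
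\[
U_j=\Big\{\lambda_j<10C\eps_j,\ \lambda_{j-1}>\frac{\eps_{j-1}}{10C}\Big\},\qquad
A_j=U_j\cap\Big\{\lambda_j>\frac{\eps_j}{10C}\Big\}.
\]

At a point $x\in U_j$, the $j+1$ largest coordinates are at least $\eps_{j-1}/(20C)$, and the others are $O(\eps_j)$. The largest ones determine a $j$-simplex $G_j=G_j(x)$, which is a face of the carrier of $x$ and is locally constant in $x$. We can write $x=y+z$, with $y$ interior to $G_j$ and $z\perp G_j$. The vector $z$ lies in the \emph{normal cone} of $G_j$, the union over all simplices containing $G_j$ of their inward directions orthogonal to $G_j$.

Within a given simplex, let $D_j$ be the squared distance to its $j$-skeleton. Then $D_j=|z|^2$ on $U_j$. Fix a smooth function $\theta$ with $\theta(s)=s$ for $|s|\leq2$ and $\theta(s)=0$ for $|s|\geq3$, and put $\theta_j(s)=\eps_j^2\theta(s/\eps_j^2)$. Starting from $q_n=D_n=0$, define
\begin{equation}\label{eqn:q}
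q_k=D_k-\sum_{j>k}\theta_j(q_j).
\end{equation}
Note that $q_k=D_k+O(\eps_{k+1}^2)$ everywhere.

\begin{proposition}\label{prop:q}
Let $0\leq k<n$, and write points of $A_k$ as $x=y+z$.
\begin{enumerate}
\item On $A_k$, the function $q_k$ does not depend on the simplex in which it is computed, and it is smooth on each simplex. For each $G_k$ it is a function of $z$ alone, and $\nabla q_k=2z+O(\eps_{k+1})$.
\item The vector $\nabla q_k(x)$ is tangent to the carrier of $x$.
\item Suppose $l>k$ and $q_l(x)<2\eps_l^2$. Then $x\in U_j$ for some $j$ with $k<j\leq l$, and near $x$ the function $q_k$ depends only on the orthogonal projection to $\aff G_j(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $j$ be the least index greater than $k$ with $\lambda_j(x)<\eps_j/C$. For part (3), replace $j$ by $\min(j,l)$. In either case $|q_j|<2\eps_j^2$ near $x$, so $\theta_j(q_j)=q_j$ there. Equation \ref{eqn:q} gives $\sum_{i\geq j}\theta_i(q_i)=D_j$, and hence near $x$
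\begin{equation}\label{eqn:local q}
q_h=D_h-D_j-\sum_{h<i<j}\theta_i(q_i),\qquad k\leq h<j.
\end{equation}

For $k<i\leq j$ we have $\lambda_{i-1}(x)>\eps_{i-1}/(10C)$. So either $x\in U_i$, or else $\lambda_i(x)\geq10C\eps_i$. In the second case $q_i>3\eps_i^2$ near $x$, and the term $\theta_i(q_i)$ vanishes. In particular $x\in U_j$, and we need only consider indices $i$ with $x\in U_i$.

For these indices $G_k\subset G_i\subset G_j$. The difference $D_i-D_j$ is the squared distance to $\aff G_i$ of the projection of the point to $\aff G_j$. By downward induction in Equation \ref{eqn:local q}, $q_k$ is a smooth function of the component that is parallel to $G_j$ and orthogonal to $G_k$. This proves (2) and (3).

The first choice of $j$ and the resulting formula involve only the carrier of $x$, so $q_k$ is well defined. It is locally independent of $y$, and for fixed $G_k$ and $z$ the admissible points $y$ form a convex set. Finally, $\nabla D_i=O(\eps_i)$ on $U_i$ and the $\theta_i'$ are uniformly bounded, so Equation \ref{eqn:local q} gives the gradient estimate.
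\end{proof}

\subsection{The decomposition}

Put $X_0=K$, and for $0\leq k<n$ define
\[
X_{k+1}=X_k\cap\{q_k\geq\eps_k^2\},\qquad
Z_k=X_k\cap\{q_k\leq\eps_k^2\},\qquad
W_k=Z_k\cap X_{k+1}.
\]
On $X_k$ we have $\lambda_{k-1}\geq\eps_{k-1}/(2C)$. Thus the points of $X_k$ with $\eps_k^2/5\leq q_k\leq2\eps_k^2$ lie in $A_k$, and these sets are well defined. Their linear models are given by the rational numbers $\delta_k=\eps_k/(4C)$:
\[
Y_k=\{x\in K:\lambda_i(x)\geq\delta_i\text{ for }0\leq i<k\}.
\]
The intersection of $Y_k$ with a simplex is defined by the linear inequalities $\lambda_G\geq\delta_{\dim G}$ for $\dim G<k$. So $Y_k$ is a polyhedron.

\begin{proposition}\label{prop:decomposition}
The following hold for $0\leq k<n$.
\begin{enumerate}
\item $Z_k$ is the disjoint union, over the $k$-simplices $G$, of orthogonal products $(G\cap X_k)\times B_G$, where $B_G$ is a neighborhood of the origin in the normal cone of $G$.
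\item There is a cellwise diffeomorphism $Y_k\to X_k$ that carries $Y_{k+1}$ onto $X_{k+1}$ and $Y_k\cap\{\lambda_k\leq\delta_k\}$ onto $Z_k$. It is the identity outside an $O(\eps_0)$-neighborhood of the $k$-skeleton. Each $B_G$ is cellwise diffeomorphic to the part $\{\lambda_G\leq\delta_k\}$ of the normal cone.
\item $W_k$ is an orthogonal wall in $X_k=Z_k\cup X_{k+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $x=y+z\in U_k$ and $q_k(x)\leq\frac32\eps_k^2$. We claim that $x\in X_k$ if and only if $y\in X_k$. If either point is in $X_k$, the segment joining them lies in $U_k$ and satisfies $q_k<2\eps_k^2$. Assume inductively that the segment lies in $X_i$, where $i<k$. By Proposition \ref{prop:q}(3), $q_i$ is constant on the segment near any point where it equals $\eps_i^2$. Hence $q_i-\eps_i^2$ has constant sign there, and the segment lies in $X_{i+1}$. This proves the claim. Part (1) follows from the claim and Proposition \ref{prop:q}(1).

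Consider the flow of $\nabla q_k$ in the region
\[
X_k\cap\{\lambda_k\geq\delta_k/2,\ q_k\leq\tfrac32\eps_k^2\}\subset A_k.
\]
It preserves the simplices of $K$ and acts on $z$ alone. By the claim and its proof, it preserves $X_k$ and the walls $W_i$ with $i<k$. Since $\lambda_k$ is linear in $z$ on each simplex,
\[
d\lambda_k(\nabla q_k)=2\lambda_k+O(\eps_{k+1})>0.
\]
So each flow line crosses the hypersurfaces $\lambda_k=\delta_k/2$, $\lambda_k=\delta_k$, $q_k=\eps_k^2$, and $q_k=\frac32\eps_k^2$ once each, transversally and in that order. Slide points along the flow lines, by a fixed smooth rule supported between the first and last crossings, so as to take the second crossing to the third. This gives a cellwise diffeomorphism $\phi_k$ of $X_k$ that carries $X_k\cap\{\lambda_k\geq\delta_k\}$ onto $X_{k+1}$. As it acts on $z$ alone, it also gives the statement about $B_G$.

Let $l>k$. Where $\lambda_l<4\delta_l$, Proposition \ref{prop:q}(3) shows that the flow is parallel to some $G_j$ with $j\leq l$, and so $\lambda_l$ is constant along it. Therefore $\phi_k$ preserves the sign of $\lambda_l-\delta_l$. The composition $\phi_k\circ\dots\circ\phi_0$ has the properties in (2).

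For (3), take $\nu=\nabla q_k/|\nabla q_k|$ and multiply it by a cutoff function of $q_k$ supported where $q_k<\frac32\eps_k^2$.
\end{proof}

\section{Euclidean geometry}\label{sec:euclidean}

What remains after the $Z_k$ are removed is $X_n$. It has one component in the interior of each $n$-simplex, which we call a \emph{core}. We will see that the facets of a core meet at right angles. To mesh a core, we round off its corners and then sweep the rest onto a round ball.

\subsection{Rounding a corner}

Let
\[
R_m=\{u\in[0,2]^m:|u|\geq1\},
\]
with the Euclidean metric. A radial diffeomorphism, compatible with the coordinate faces, identifies $R_m$ with the polytope $[0,2]^m\cap\{\sum u_j\geq1\}$.

For $n=2$ we use the following consequence of a theorem of Bishop \cite{Bis}. \emph{There is a constant $\alpha<\pi/2$ such that every simple polygon whose interior angles are at least $\pi/2$ has a face-to-face triangulation, with added vertices allowed, in which every angle is at most $\alpha$.} The angles are then also at least $\pi-2\alpha$.

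\begin{proposition}\label{prop:corner}
$R_m$ is meshable for $1\leq m\leq n$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:low}, only $m=n$ needs proof.

Suppose $n=2$. Replace the arc of $R_2$ by $p$ equal chords, and triangulate the resulting polygon by Bishop's theorem. There is a radial map from the polygon onto $R_2$ that differs from the identity by a map with Lipschitz constant $O(1/p)$. Move the vertices by this map, and then bend each boundary edge along the circle onto its arc. On a triangle with such an edge $ab$, the bending adds $x_ax_b\,e(x_b)$, where $x_a,x_b$ are barycentric coordinates and $t(1-t)e(t)$ is the displacement from chord to arc. The resulting map has derivative within $O(1/p)$ of the identity on each triangle and is a homeomorphism on the boundary. For large $p$ it is therefore a smooth subdivision of $R_2$, and every triangle is acute in the pulled back metric at each of its points. Cut each triangle into $\lceil N\rceil^2$ similar triangles and use zero weights. Proposition \ref{prop:transfer} finishes this case.

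Suppose $n\geq3$. Write $u=(r\omega,s)$, where $s=u_n$ and $\omega$ lies in the part $S_+$ of the unit sphere of $\R^{n-1}$ with nonnegative coordinates. The function
\[
f=\frac{|u|-1}{(|u|-1)+(2-s)}
\]
is $0$ on the sphere $|u|=1$ and $1$ on the plane $s=2$. It is invariant under rotations about the $s$-axis and has no critical point near that axis. Its gradient lines issuing from a small cap about the axis sweep out a region $E_1\subset R_n$. This is the product of a simplex and an interval, with orthogonal factors, so it is meshable by Proposition \ref{prop:slab}. Its outer side is $\gamma\times S_+$, where $\gamma$ is a curve in the $(r,s)$-plane that meets the unit circle and the line $s=2$ orthogonally.

The region $E_2=R_n\cap\{r\geq3/2\}$ is the orthogonal product of a cell of dimension $n-1$ and $[0,2]$. The region $E_3$ between $E_1$ and $E_2$ is $\Omega\times S_+$, with metric $dr^2+ds^2+r^2d\omega^2$. Here $\Omega$ is a curved pentagon in $\{r>0\}$ with five right angles. All four factors have dimension less than $n$, so $E_2$ and $E_3$ are meshable by Propositions \ref{prop:low} and \ref{prop:product}.

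In all three pieces, parametrize $S_+$ by radial projection of the standard simplex. Parametrize $\Omega$ by a convex pentagon so as to match $E_1$ and $E_2$ along the two disjoint sides $\gamma$ and $r=3/2$. The pieces then form a smooth subdivision of $R_n$. Because the angles of $\Omega$ are right, the inward unit normal along those two sides extends to a vector field on $\Omega$ tangent to the other three. So $(E_1\cup E_2)\cap E_3$ is an orthogonal wall, and Propositions \ref{prop:gluing} and \ref{prop:transfer} apply.
\end{proof}

\subsection{The cores}

Make the barycenter of each $n$-simplex of $K$ a pole, with a ball of radius $\eps_0/2$. The diffeomorphisms of Proposition \ref{prop:decomposition} are the identity near these balls.

\begin{proposition}\label{prop:core}
With these poles, $X_n$ is meshable.
\end{proposition}

\begin{proof}
We describe the construction in one core $Q$, with pole $o$. Let $F_j$, $j\in J$, be its facets.

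\emph{Collars.} Facets through a common point correspond to a chain of faces $H_1<\dots<H_m$ of the $n$-simplex $H_{m+1}$. By Proposition \ref{prop:q}, near that point the function defining the facet for $H_i$ depends only on the component parallel to $H_{i+1}$ and orthogonal to $H_i$. The same is then true of the distance to that facet. Thus the distance functions $\rho_j$ to the facets, near points where several are small, depend on mutually orthogonal groups of Euclidean coordinates.

Let $\Theta_j^s$ be the flow of $\chi(\rho_j)\nabla\rho_j$, where $\chi$ equals $1$ near $0$ and has small support. These flows commute, and $\Theta_j^s$ preserves $\rho_i$ near $F_i$ for $i\neq j$. Form the polyhedron
\[
Q^+=\{(x,u)\in Q\times[0,2]^J: u_j=0\text{ unless }x\in F_j\}.
\]
For small $\eta$, the map
\[
(x,u)\longmapsto\Big(\prod_{j\in J}\Theta_j^{\eta(2-u_j)}\Big)(x)
\]
is a smooth subdivision of $Q$. For $I\subset J$ write $F_I=\bigcap_{j\in I}F_j$. On $F_I\times[0,2]^I$ we have $\rho_j=\eta(2-u_j)$ for $j\in I$, and the pulled back metric is
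\begin{equation}\label{eqn:collar metric}
h_u+\eta^2|du|^2.
\end{equation}
Here $h_u$ is a metric on $F_I$ that tends uniformly to the induced metric as $\eta\to0$.

\emph{The outer shell.} Let $S=Q^+\cap\{|u|\geq1\}$. It is the union of the cells $F_I\times R_{|I|}$ with $I\neq\emptyset$. The first factor has dimension less than $n$, and the second is meshable by Proposition \ref{prop:corner}. By the last claim of Proposition \ref{prop:product}, each cell is meshable for the metric in Equation \ref{eqn:collar metric} once $\eta$ is small. We fix such an $\eta$.

For each $j\in J$ in turn, cut every piece of $S$ obtained so far into the parts $\{u_j=0\}$ and $\{x\in F_j\}$. The final pieces are the cells above. Each cut is along an orthogonal wall. Indeed, on the part $\{x\in F_j\}$ we can use
\[
\nu=\frac{\chi(u_j)}{\eta}\Big(\frac{\partial}{\partial u_j}-\chi(|u|-1)\frac{u_j}{|u|^2}\sum_iu_i\frac{\partial}{\partial u_i}\Big).
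\]
This is a unit normal along $u_j=0$, and it is tangent to $|u|=1$ and to all other faces. Repeated use of Proposition \ref{prop:gluing} shows that $S$ is meshable.

\emph{The inner region.} The inner boundary $\Sigma=\{|u|=1\}$ of $S$ maps onto the $C^1$ hypersurface
\[
\sum_j\max(2-\rho_j/\eta,\,0)^2=1.
\]
Identify $Q$ with its linear model, a convex polytope. Rays from $o$ cross every facet transversally and outward. We may assume $\eta$ is so small that $\rho_j$ has negative radial derivative wherever $\rho_j\leq2\eta$. The hypersurface is then a $C^1$ radial graph about $o$. Mollify its radial function. A radial diffeomorphism, equal to the identity near $\partial Q$ and as $C^1$-close to the identity as we wish, moves it to a smooth radial graph $\Sigma'$. Compose $S\to Q$ with this diffeomorphism. By the tolerance, $S$ is still meshable.

Between $\Sigma'$ and $\partial B_o$, take the function that is affine on each ray and runs from $0$ on $\Sigma'$ to $1$ on $\partial B_o$. It is smooth and has no critical points. Its level sets and gradient lines identify this region with $\Sigma\times[0,1]$, with orthogonal factors. The region is meshable by Proposition \ref{prop:slab}. The unit vector field along the second factor, cut off, shows that $\Sigma$ is an orthogonal wall. Thus $S\cup(\Sigma\times[0,1])$ is meshable. It is a smooth subdivision of $Q$ with the interior of $B_o$ deleted, so Proposition \ref{prop:transfer} completes the proof.
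\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
For $n\leq1$, the complex $K$ itself is uniformly positive with zero weights. Let $n\geq2$ and assume the theorem in dimension $n-1$.

For $1\leq k\leq n-1$, the factors in Proposition \ref{prop:decomposition}(1) have dimensions $k$ and at most $n-k$, both less than $n$. So $Z_k$ is meshable by Propositions \ref{prop:low} and \ref{prop:product}. Starting from Proposition \ref{prop:core} and gluing along $W_{n-1},\dots,W_1$ in that order, we find that $X_1$ is meshable.

Now make the vertices of $K$ poles as well, with balls of radius $\eps_0/2$. On $Z_0$ with the interiors of these balls deleted, consider
\[
f=D_0+\zeta(D_0/\eps_0^2)(q_0-D_0),
\]
where the smooth function $\zeta$ is $0$ below $1/3$ and $1$ above $2/3$. The function $f$ is constant on the spheres and on $W_0$. By Proposition \ref{prop:q}, its gradient is tangent to the simplices of $K$ and equals $2z+O(\eps_1)$, which is nonzero. So the region is $W_0\times[0,1]$ with orthogonal factors, and it is meshable by Proposition \ref{prop:slab}. Glue it to $X_1$ along $W_0$. By Proposition \ref{prop:transfer}, $K$ is meshable with both kinds of poles.

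It remains to treat the simplices that contain a pole. Dilate the mesh $T_N$ by $N$, so that the balls have radius $R=N\eps_0/2$, and give every pole the weight $(1-2t_0)R^2$. A simplex containing a pole $o$, other than $o$ itself, is the cone over a simplex $\tau$ of the uniformly positive family, with vertices on $\partial B_o$. The projection $a$ of $o$ to $\aff\tau$ is the circumcenter of $\tau$. It lies at bounded distance from $\tau$, and $|o-a|^2=R^2+O(1)$. So Proposition \ref{prop:tall} applies with $m=1$ and $b_1=o$. Choose $t_0$ small and then fix one large $N$. The cones now have uniformly interior centers, and they have bounded shape and weights because $N$ is fixed. Undoing the dilation, and dividing the weights by $N^2$, gives the required subdivision.
\end{proof}

\section{Hyperbolic, spherical, and Riemannian geometry}\label{sec:curved}

Theorem \ref{thm:uniform} and Proposition \ref{prop:low} show that every Riemannian polyhedron is meshable, without poles. The remaining theorems follow from this.

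\begin{proof}[Proof of Theorem \ref{thm:riemannian}]
The triangulation makes $M$ a Riemannian polyhedron. In a mesh $T_N$, the Riemannian length of an edge, multiplied by $N$, differs by $o(1)$ from its length in $N^2g_x$ for any point $x$ of a simplex containing it. For large $N$ this is within the tolerance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The Euclidean case follows from Theorem \ref{thm:uniform} and Equation \ref{eqn:pythagoras}. If $\G=\S$, put $\kappa=1$ and let $\langle\cdot,\cdot\rangle$ be the dot product. If $\G=\H$, put $\kappa=-1$ and let $\langle\cdot,\cdot\rangle$ be the negative of the Lorentzian product in the hyperboloid model. In both cases, points $v_i,v_j$ at a small distance $\ell_{ij}$ satisfy
\[
\langle v_i,v_j\rangle=1-\kappa\ell_{ij}^2/2+O(\ell_{ij}^4).
\]

Parametrize each simplex of $K$ by central projection from the affine simplex with the same vertices. These parametrizations agree on faces. They make $K$ a Riemannian polyhedron whose linear subdivisions are geodesic subdivisions. Take its meshes $T_N$, with weights $w_i$. As in the previous proof, the Euclidean simplices with edge lengths $N\ell_{ij}$ and these weights are uniformly positive. By Equation \ref{eqn:center}, the barycentric coordinates $x_j$ of such a Euclidean center are determined by the linear conditions
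\begin{equation}\label{eqn:flat system}
\sum_jx_j=1,\qquad w_i-\sum_jx_jN^2\ell_{ij}^2\ \text{ is independent of $i$}.
\end{equation}
By bounded shape, these systems are uniformly nonsingular.

For a simplex $\sigma\in T_N$ with vertices $v_i$, we look for a vector $\hat c_\sigma=\sum_jx_jv_j$ such that
\begin{equation}\label{eqn:curved system}
\sum_jx_j=1,\qquad e^{\kappa w_i/(2N^2)}\langle\hat c_\sigma,v_i\rangle\ \text{ is independent of $i$}.
\end{equation}
Subtract $\sum_jx_j$ from the last expression and multiply by $2\kappa N^2$. The resulting system has the coefficients of Equation \ref{eqn:flat system}, up to $O(N^{-2})$. For large $N$ it therefore has a unique solution, and all $x_j$ are positive. Let $c_\sigma$ be the central projection of $\hat c_\sigma$ to $\G$. It is interior to $\sigma$.

Suppose $\tau<\sigma$. By Equation \ref{eqn:curved system}, the products of $\hat c_\sigma$ with the vertices of $\tau$ are proportional to those of $\hat c_\tau$. Hence $\hat c_\sigma$ is a multiple of $\hat c_\tau$ plus a vector orthogonal to the linear span of $\tau$. This says that the geodesic from $c_\tau$ to $c_\sigma$ is orthogonal to $\tau$. The points $c_\sigma$ thus form a positive duality structure on $T_N$.
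\end{proof}

\end{document}
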